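\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\newtheorem{maintheorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{procedure}{Procedure}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\e}{\epsilon}
\newcommand{\emb}{\operatorname{emb}}
\newcommand{\whp}{\textbf{whp}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}

\title{Packing $H$-factors in random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H$ be any fixed graph with $h$ vertices and at least one edge. We prove that when $p$ is a large constant multiple of the threshold for an $H$-factor, or larger, the maximum number of edge-disjoint $H$-factors in $G_{n,p}$ is with high probability
\[
(1\pm\e)\,h\min_{J\subseteq H,\ e(J)>0}\frac{n^{v(J)-1}p^{e(J)}}{\emb(J,H)},
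\]
where $\emb(J,H)$ is the number of embeddings of $J$ in $H$. The only exceptions are finitely many windows $p=\Theta(n^{-a})$ in which the minimizing subgraph changes. There the formula can fail, but it still gives the order of magnitude. The main step is a theorem which completes many edge-disjoint almost-factors simultaneously, with no logarithmic loss.
\end{abstract}

\section{Introduction}

Fix a graph $H$ with $h$ vertices and at least one edge. A \emph{tiling} is a set of vertex-disjoint copies of $H$, and an \emph{$H$-factor} of a graph is a tiling in that graph which misses no vertex. We always assume that $h$ divides the number $n$ of vertices. The question of when $G_{n,p}$ has an $H$-factor was answered for $H=K_2$ by Erd\H{o}s and R\'enyi \cite{ER} and for trees by \L uczak and Ruci\'nski \cite{LR}. Johansson, Kahn and Vu \cite{JKV} found the threshold for all strictly 1-balanced graphs, a class which includes cliques and cycles. For these graphs the leading constant is now also known \cite{Kahn,Rio,Hec,BHKMP}.

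Less is known about the maximum number $\phi_H(G)$ of edge-disjoint $H$-factors. Bal, Frieze, Krivelevich and Loh \cite{BFKL} showed that if $H$ is a tree and $np\gg\log^2n$, then \whp\footnote{That is, with probability tending to $1$ as $n\to\infty$.} such factors can cover almost all edges of $G_{n,p}$. They reached $np\ge C\log n$ under an extra divisibility condition, and conjectured that this condition is unnecessary. Ferber and Samotij \cite{FS} packed spanning trees, and Ferber and Vu \cite{FV} packed perfect matchings in random hypergraphs, in each case when the degrees exceed a power of $\log n$. For constant $p$, the work of Kim, K\"uhn, Osthus and Tyomkyn \cite{KKOT} covers every $H$. All these results say that almost every edge can be used. For general $H$ this is false on much of the range: at $p=n^{-0.6}$ there are triangle factors, but almost no edge lies in a triangle.

In this paper we determine $\phi_H(G_{n,p})$ for general $H$. For $J\subseteq H$ let $\mu_J=n^{v(J)}p^{e(J)}$, and let $\emb(J,G)$ count the injective homomorphisms from $J$ to $G$. If $J$ has an edge, then edge-disjoint copies of $H$ contain different copies of $J$, so
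\begin{equation}\label{upper}
\phi_H(G)\cdot\frac nh\cdot\emb(J,H)\le\emb(J,G).
\end{equation}
This suggests comparing $\phi_H(G_{n,p})$ with
\[
\kappa=\frac hn\,\min_{J\subseteq H,\ e(J)>0}\frac{\mu_J}{\emb(J,H)} .
\]

To describe the range of $p$, let $d$ be the maximum of $e(J)/(v(J)-1)$ over subgraphs with an edge, and call the subgraphs attaining it \emph{tight}. A graph is \emph{strictly 1-balanced} if it is its own only tight subgraph. If some vertex of $H$ lies in no tight subgraph, put $p_H=n^{-1/d}$. Otherwise put $p_H=n^{-1/d}(\log n)^{1/s}$, where $s$ is the least integer such that each vertex lies in a tight subgraph with at most $s$ edges. For $p\ll p_H$ there is \whp\ no $H$-factor; see \cite[Section~1]{JKV}.

\begin{definition}
A number $a\in(0,1/d)$ is \emph{critical} if the minimum of $v(J)-a\,e(J)$, over subgraphs $J\subseteq H$ with an edge, is attained by two subgraphs with different numbers of edges. We call $p$ \emph{$C$-generic} if $p\ge Cp_H$ and $p\notin(n^{-a}/C,\,Cn^{-a})$ for each of the finitely many critical $a$.
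\end{definition}

\begin{maintheorem}\label{main}
For every $H$ and $\e>0$ there is $C$ such that, if $p$ is $C$-generic, then \whp
\[
\phi_H(G_{n,p})=(1\pm\e)\kappa .
\]
Moreover, $\phi_H(G_{n,p})=\Theta(\kappa)$ \whp\ for every $p\ge Cp_H$.
\end{maintheorem}

For example, the only critical exponent of $K_r$ with $r\ge3$ is $2/(r+1)$, and
\[
\kappa=\min\left\{\frac{np}{r-1},\ \frac{n^{r-1}p^{\binom r2}}{(r-1)!}\right\}.
\]
For a triangle with a pendant edge, $p_H=n^{-2/3}$ and $\kappa=\min\{np/2,\,2n^2p^3/3\}$. A tree has no critical exponent, and in this special case the theorem is the conjecture of \cite{BFKL}. The theorem also includes the existence of a single factor for $p\ge Cp_H$, as predicted in \cite{JKV}; we do not assume this or its known cases \cite{JKV,GM}. The critical windows cannot simply be dropped. For $H=K_3$ and $p=n^{-1/2}$ we have $\kappa=np/2$, but a fraction $e^{-1}+o(1)$ of the edges lie in no triangle.

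Theorem~\ref{main} follows from two results. Put
\[
\Psi=\min_{e(J)>0}\frac{\mu_J}{n},\qquad
\Psi_v=\min_{e(J)>0,\ v\in V(J)}\frac{\mu_J}{n},\qquad
\Psi^*=\max_{v\in V(H)}\Psi_v .
\]
Then $\kappa=\Theta(\Psi)$ and $\Psi\le\min\{np,\Psi^*\}$. If $p=\lambda n^{-1/d}$ with $\lambda\ge1$, then $\mu_J/n=\lambda^{e(J)}$ for tight $J$, while $\mu_J/n\ge n^{\Omega(1)}\lambda^{e(J)}$ for every other $J$ with an edge. Hence, for constant $C\ge1$ and large $n$,
\begin{equation}\label{large}
p\ge Cp_H\quad\Longrightarrow\quad\Psi\ge C\ \text{ and }\ \Psi^*\ge C\log n .
\end{equation}
Call a family of edge-disjoint tilings in $K_n$ \emph{$\eta$-complete} if each tiling misses at most $\eta n$ vertices and each vertex is missed by at most $\eta\Psi^*$ tilings. Our main tool holds in the critical windows as well.

\begin{maintheorem}\label{completion}
For every $H$ and $K\ge1$ there are $\eta,C>0$ with the following property. Let $Cp_H\le p=o(1)$, and let $T_1,\dots,T_k$ be a fixed $\eta$-complete family with $k\le K\Psi$. Then \whp\ $G_{n,p}\cup T_1\cup\dots\cup T_k$ contains $k$ edge-disjoint $H$-factors.
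\end{maintheorem}

\begin{maintheorem}\label{almost}
For every $H$ and $\eta>0$ there is $C$ such that, if $p$ is $C$-generic, then \whp\ $G_{n,p}$ contains an $\eta$-complete family of $k$ tilings with $(1-\eta)\kappa\le k\le\kappa$.
\end{maintheorem}

The difficulty in Theorem~\ref{completion} is that the factors cannot be given separate random graphs. Near the threshold a vertex may lie in only $O(\log n)$ copies of $H$, while we may need order $\log n$ factors. We use an idea of Johansson, Kahn and Vu \cite{JKV}: a count of tilings which miss two vertices does not depend on the edges at those vertices, and this allows one uncovered vertex to be exchanged for another. To keep this independence in a packing problem, we never fix the earlier factors. We count all possible sequences of them together, so that they affect a given vertex only through the short list of copies they use there. The edge-deletion martingale of \cite{JKV} is replaced by a supply of random spare copies.

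Two ranges remain where we do not obtain the leading constant: $p=\Theta(p_H)$ and the critical windows. Let $\nu_H(G)$ be the maximum number of edge-disjoint copies of $H$ in $G$. Theorem~\ref{main} and its upper bound prove the following statement outside the windows.

\begin{conjecture}
If $p\gg p_H$, then \whp\ $\phi_H(G_{n,p})=(1+o(1))\,h\,\nu_H(G_{n,p})/n$.
\end{conjecture}

Throughout, $n$ is large, logarithms are natural, and $x=(1\pm\e)y$ means $|x-y|\le\e y$. Constants in $O(\cdot)$ depend only on $H$ and on any parameters shown as subscripts. We identify a copy of $H$ with an embedding when convenient, and write $D=n^{h-1}p^{e(H)}$.

\section{Concentration inequalities}

We use the inequalities of Chernoff and Azuma freely; see \cite{JLR}. Suppose that the elements of a finite set are \emph{present} independently, with arbitrary probabilities, and let $\mathcal F$ be a family of subsets, with repetitions allowed. Let $X$ count the members all of whose elements are present. Put $\mu=\mathbb EX$, and let $\Delta$ be the sum of $\mathbb P[F\cup F'\text{ is present}]$ over ordered intersecting pairs of members, including $F=F'$.

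\begin{theorem}[Janson; {\cite[Theorem 2.14]{JLR}}]\label{janson}
We have $\operatorname{Var}X\le\Delta$ and $\mathbb P[X\le\mu-t]\le e^{-t^2/2\Delta}$.
\end{theorem}

For the embeddings of a subgraph of $H$ in $G_{n,p}$, sorting pairs by their intersection gives $\Delta=O(\mu^2/n\Psi)$. For the embeddings of $H$ with the image of $v$ prescribed, it gives $\Delta=O(\mu^2/\Psi_v)$. We need a standard version of Theorem~\ref{janson} which allows deletions.

\begin{lemma}\label{robust}
Suppose that members of $\mathcal F$ have size at most $r$, that $\Delta\le M\mu^2/\zeta$, and that $\gamma>0$ is small in terms of $M$. With probability at least $1-e^{-\gamma^3\zeta}$, at least $(1-(r+1)\gamma)\mu$ members remain present after the deletion of any $\gamma^3\zeta$ elements.
\end{lemma}
\begin{proof}
Delete each element independently with probability $\gamma$. The new mean is at least $(1-r\gamma)\mu$, so fewer than $(1-(r+1)\gamma)\mu$ members survive with probability at most $e^{-\gamma^2\zeta/2M}$. If the conclusion fails, this happens with conditional probability at least $\gamma^{\gamma^3\zeta}$. Divide the first bound by the second.
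\end{proof}

\begin{theorem}[Kim, Vu \cite{KV}]\label{kimvu}
Let $f$ be a multilinear polynomial of degree at most $r$, with nonnegative coefficients, in $n^{O(1)}$ independent Bernoulli variables. If all partial derivatives of positive order have bounded expectation, then $|f-\mathbb Ef|\le(1+\mathbb Ef)^{1/2}\log^{3r}n$ with probability $1-n^{-\omega(1)}$.
\end{theorem}

\begin{theorem}[Dvoretzky, Kiefer, Wolfowitz; see \cite{Mas}]\label{dkw}
Take at most $N$ independent, identically distributed real random variables. With probability at least $1-2e^{-2t^2/N}$, for every $\theta$ the number of them exceeding $\theta$ is within $t$ of its expectation.
\end{theorem}

Our last tool, in the spirit of Riordan's coupling \cite{Rio}, extracts nearly uniform samples from a random set. Suppose that every element is present with probability $p$, that all members of $\mathcal F$ have size $r$, and that $\mu_0>0$. To \emph{sample with parameter $\mu_0$}, repeat the following step. Let $a$ be the number of members which are present and disjoint from those chosen so far. Choose one of them, each with probability $1/\max\{a,\mu_0\}$; with the remaining probability, record a \emph{blank}.

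\begin{lemma}\label{sampler}
Conditional on the earlier outcomes of the sampling, a given member is chosen with probability at most $p^r/\mu_0$.
\end{lemma}
\begin{proof}
Given the outcomes, the law of the unchosen elements is the product measure weighted by factors $1/\max\{a,\mu_0\}$ and $\max\{0,1-a/\mu_0\}$. These are decreasing functions of the set of present elements. By Harris's inequality, a member disjoint from those already chosen is present with conditional probability at most $p^r$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Theorem~\ref{janson} and Chebyshev's inequality give $\emb(J,G_{n,p})=(1+o(1))\mu_J$ \whp\ for every $J\subseteq H$. So the upper bound follows from \eqref{upper}.

For the lower bound, first suppose that $p\le1/\log n$. Put $\delta=\e/2e(H)$. Then $G_{n,p}$ contains the union of independent graphs $G'\sim G_{n,(1-\delta)p}$ and $G''\sim G_{n,\delta p}$. Let $\eta$ be given by Theorem~\ref{completion} for $K=h\delta^{-e(H)}$. Apply Theorem~\ref{almost} to $G'$ with parameter $\min\{\eta\delta^{e(H)},\e/2\}$. We obtain between $(1-\e)\kappa$ and $h\Psi$ tilings. Replacing $p$ by $\delta p$ multiplies $\Psi$ and $\Psi^*$ by at least $\delta^{e(H)}$, so Theorem~\ref{completion} applies to these tilings and $G''$.

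If $p>1/\log n$, color the edges at random with $\lceil\log n\rceil$ colors. Each color class is a random graph to which the previous case applies, so \whp\ all but a vanishing fraction of the classes satisfy the conclusion. In this range $\kappa=hnp/2e(H)$ is linear in $p$, and we may add the resulting bounds.

Finally, if $p$ lies in a critical window, decrease it to the lower end of the window. This changes $\kappa$ by a bounded factor, which proves the last assertion.\qed

\section{Proof of Theorem \ref{completion}}

Choose $\beta>0$ small in terms of $H$, then $\gamma$ small in terms of $H,K,\beta$, and finally $C$ large. Set
\begin{gather*}
\alpha=\gamma^7,\qquad \eta=\gamma^8,\qquad \xi=\gamma\alpha^h,\qquad \rho=\gamma^{1/4h},\\
N=\lfloor\gamma^4\Psi^*\rfloor,\qquad q=\lfloor\alpha n\rfloor,\qquad m=\lfloor(1-\rho)q\rfloor .
\end{gather*}
By \eqref{large} we have $N\ge\gamma^4C\log n/2$. Also
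\begin{equation}\label{sizes}
k=o(n),\qquad kq\le\gamma^6n\Psi\le2\gamma^2nN .
\end{equation}
Let $Y_i$ be the set of vertices missed by $T_i$, and let $E_0$ be the union of the $T_i$, viewed as a graph. Fix $v^*\in V(H)$ with $\Psi_{v^*}=\Psi^*$, and let $b$ be its degree.

\begin{procedure}\label{proc}
Carry out the following steps with independent randomness.
\begin{enumerate}
\item[\textbf{P1}] Generate $G_0\sim G_{n,p}$. Let $\cB$ be the set of embeddings of $H-v^*$ in $G_0$. We call them \emph{bodies}. For $B\in\cB$, let $\partial B$ be the image of the neighborhood of $v^*$.
\item[\textbf{P2}] For each vertex $x$, generate a $p$-random set $\Gamma_x\subseteq[n]$. Sample $N$ times from the family $(\partial B)_{B\in\cB}$ in $\Gamma_x$, with parameter $(1-C_0\gamma)D$, obtaining bodies $B_{x,1},\dots,B_{x,N}$. The pair $(x,B_{x,a})$ is the \emph{link copy} with \emph{root} $x$ and \emph{position} $(x,a)$.
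\item[\textbf{P3}] Generate $G_1\sim G_{n,p}$. Sample $kq$ embeddings of $H$ in $G_1$, with parameter $(1-C_0\gamma)nD$. Split these \emph{spare copies} into $k$ consecutive blocks of length $q$.
\end{enumerate}
\end{procedure}

Here $C_0=e(H)+2$. Link copies are distinguished by their positions. Join each $x$ to the other vertices of $\Gamma_x$; then a link copy whose body avoids its root is a copy of $H$. The union of all the edges generated is contained in a copy of $G_{n,4p}$. Since scaling $p$ by $4$ changes $\Psi$ and $\Psi^*$ by bounded factors, it suffices to find the factors among the link copies, the spare copies and the $T_i$.

By Lemma~\ref{robust}, \whp\ no blank occurs. In P2 we apply that lemma to the edges of $G_0$ and the elements of $\Gamma_x$ together, with $\zeta=\Psi^*$, and take a union bound over $x$. In P3 we apply it with $\zeta=n\Psi$ and use \eqref{sizes}.

Next, \whp\ $G_0$ has the following properties.
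\begin{enumerate}
\item[(B1)] $|\cB|=(1+o(1))Dp^{-b}$.
\item[(B2)] For all vertex sets $(U_v)_{v\ne v^*}$, the fraction of bodies mapping each $v$ into $U_v$ is at most $\prod_v(|U_v|/n)+\xi$.
\item[(B3)] Any set of at most $\gamma^3n\Psi$ edges meets an $O(\gamma)$ fraction of the bodies.
\end{enumerate}
Indeed, (B1) is Chebyshev's inequality and (B3) is Lemma~\ref{robust}. Theorem~\ref{janson} gives the lower bound corresponding to (B2), with error $\xi/2^h$, with failure probability $e^{-\Omega(\xi^2n\Psi)}$. As $\Psi\ge C$, we can take a union bound over all choices of sets. Applying these lower bounds with some of the $U_v$ replaced by their complements gives (B2).

Given such a $G_0$, Lemma~\ref{sampler} shows that each $B_{x,a}$ takes any given value in $\cB$ with conditional probability at most $(1+O(\gamma))/|\cB|$. Define the \emph{uniform model} by taking all $B_{x,a}$ to be independent and uniform in $\cB$. Then:
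\begin{equation}\label{compare}
\parbox{0.85\textwidth}{any blank-free outcome of the sequences at $j$ given roots has probability at most $e^{O(\gamma)jN}$ times its probability in the uniform model.}
\end{equation}

Call a link copy \emph{$i$-clumped} if it maps two vertices of $H$ into the same member of $T_i$. Call a set of link copies \emph{sparse} if it has at most $kq$ members and each vertex lies in at most $k$ of them.

\begin{lemma}\label{links}
The following hold \whp.
\begin{enumerate}
\item[(i)] For all vertex sets $(U_v)_{v\in V(H)}$, the number of link copies mapping each $v$ into $U_v$ is at most $\big((1+O(\gamma))\prod_v(|U_v|/n)+O(\xi)\big)nN$.
\item[(ii)] For each $i$, at most $\xi nN$ link copies are $i$-clumped.
\item[(iii)] For each sparse set $S$, at most $2\sqrt\gamma\,nN$ link copies have an edge in $E_0$, in $G_1$, or in a member of $S$.
\end{enumerate}
\end{lemma}
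\begin{proof}
Part (i) follows from (B2), Azuma's inequality and a union bound, since $N\to\infty$.

Averaging over $G_0$, each $B_{x,a}$ equals a given injection of $V(H)\setminus\{v^*\}$ with probability at most $2n^{1-h}$. So the expected number of $i$-clumped link copies is $O(N)$, and (ii) follows from Markov's inequality because $k=o(n)$. In the same way, \whp\ only $o(nN)$ link copies have an edge in $E_0\cup G_1$.

For the rest of (iii), work in the uniform model. Fix the positions of $S$ and condition on the link copies there. If they form a sparse set, their union has at most $\gamma^3n\Psi$ edges and maximum degree $o(n)$. By (B2) and (B3), every other link copy shares an edge with this union with probability $O(\gamma)$. More than $\sqrt\gamma\,nN/2$ do so with probability at most $e^{-\sqrt\gamma\,nN/2}$. This outweighs the $e^{O(\gamma\log(1/\gamma))nN}$ choices of positions and the factor in \eqref{compare}.
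\end{proof}

We will complete $T_i$ by removing $q$ of its members and tiling the freed vertices together with $Y_i$. This will take $m$ link copies and
\[
\ell_i=q-m+|Y_i|/h\in[\rho q,2\rho q]
\]
spare copies. The following definitions are recursive.

\begin{definition}
A \emph{history of length $i$} is a sequence of complete states for the indices $1,\dots,i$, each a state over the history preceding it. Given a history $P$ of length $i-1$, let $E(P)$ be the union of $E_0$ and all copies used in $P$. A \emph{state over $P$} is a triple $(Q,M,I)$ such that:
\begin{itemize}
\item $Q$ is a set of $q$ members of $T_i$, containing no \emph{saturated} vertex, meaning a vertex which lies in at least $\gamma N$ of the sets $V(Q')$ occurring in $P$;
\item $M$ is a set of $m$ link copies, and $I$ is a set of spare copies from block $i$;
\item the members of $M\cup I$ are vertex-disjoint copies of $H$ inside $V(Q)\cup Y_i$, and have no edge in $E(P)$.
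\end{itemize}
The vertices of $V(Q)\cup Y_i$ not covered by $M\cup I$ are \emph{vacant}. The state is \emph{complete} if $|I|=\ell_i$, that is, if no vertex is vacant.
\end{definition}

A history of length $k$ gives the required factors $(T_i\setminus Q)\cup M\cup I$. In any history $P$, the link copies form a sparse set, and $E(P)$ has maximum degree at most $2hk=o(n)$. Each vertex is the root of at most $\gamma N+1+\eta\Psi^*\le3\gamma N$ link copies of $P$. By \eqref{sizes}, at most $hkq/\gamma N=O(\gamma n)$ vertices are saturated.

In the next two lemmas we assume the conclusions of Lemma~\ref{links}, and $P$ is any history of length $i-1$. Put
\[
\Lambda=\alpha^{-q}(\alpha^{h-1}N)^m .
\]
A link copy is \emph{crossing} if its vertices lie in $h$ different members of $T_i$.

\begin{lemma}\label{start}
There is $C_1=C_1(H)$ such that at least $\Lambda e^{-C_1q}$ states over $P$ have $I=\emptyset$.
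\end{lemma}
\begin{proof}
Let $T'$ consist of the members of $T_i$ with no saturated vertex. It misses $O(\gamma n)$ vertices. Call a link copy \emph{usable} if it is crossing, lies in $V(T')$, and has no edge in $E(P)$. By Lemma~\ref{links}, all but $O(\sqrt\gamma\,nN)$ link copies are usable.

Put $\sigma=(hq/n)^hnN$, and choose a $q$-subset $Q$ of $T'$ at random. The number of usable copies in $V(Q)$ has mean at least $(1-O(\sqrt\gamma))\sigma$. By Lemma~\ref{links}(i), it never exceeds $(1+O(\gamma))\sigma$. So it is at least $(1-O(\sqrt\gamma))\sigma$ for at least half of the choices of $Q$, and hence for at least $\alpha^{-q}e^{-O(q)}$ choices.

Fix such a $Q$, and let $U\subseteq V(Q)$ have size at least $\rho hq$. Use Lemma~\ref{links}(i) to subtract the link copies which map some vertex into $V(Q)\setminus U$. The number of usable copies in $U$ is then at least
\[
\big((|U|/hq)^h-O(\sqrt\gamma)\big)\sigma\ge\tfrac12(|U|/n)^hnN,
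\]
because $\rho^h=\gamma^{1/4}$. Choosing the members of $M$ greedily gives at least
\[
\frac1{m!}\prod_{a=0}^{m-1}\frac12\Big(\frac{h(q-a)}n\Big)^hnN\ge(\alpha^{h-1}N)^me^{-O(q)}
\]
possibilities.
\end{proof}

The next lemma says that few states are concentrated on a small set of link copies. It is important that the factor $e^{O(q)}$ does not depend on $\alpha$. This is why $Q$ is allowed to vary.

\begin{lemma}\label{spread}
Let $\mathcal H$ be a set of at most $3\beta nN$ link copies. At most $\Lambda e^{O(q)}\beta^{q/5h^2}$ states over $P$ satisfy $|M\cap\mathcal H|\ge m/2$.
\end{lemma}
\begin{proof}
There are at most $2^q$ choices of $I$. Each set $V(Q)\cup Y_i$ contains $O(\alpha^hnN)$ link copies, by Lemma~\ref{links}(i). By part (ii) of that lemma, the number of pairs $(Q,M)$ in which at least $a=\lceil m/8\rceil$ members of $M$ are $i$-clumped is at most
\[
\binom nq\binom{\beta\alpha^hnN}{a}\binom{O(\alpha^hnN)}{m-a}\le\Lambda e^{O(q)}\beta^a .
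\]
In the remaining states, at least $m/2-m/8-|Y_i|\ge m/4$ members of $M\cap\mathcal H$ are crossing. Each of them shares a member of $T_i$ with at most $h(h-1)$ others. So some $a=\lceil m/4h^2\rceil$ of them meet $ha$ different members of $T_i$, all of which belong to $Q$. Choose these link copies first, then the rest of $Q$, then the rest of $M$. The number of possibilities is at most
\begin{align*}
\binom{3\beta nN}{a}\binom n{q-ha}\binom{O(\alpha^hnN)}{m-a}
&\le e^{O(q)}\Big(\frac{\beta N}{\alpha}\Big)^a\alpha^{ha-q}(\alpha^{h-1}N)^{m-a}\\
&=\Lambda e^{O(q)}\beta^a.\qedhere
\end{align*}
\end{proof}

We now count over all histories at once. Fix $i$, and let $\cP$ be the set of histories of length $i-1$. A \emph{configuration of type $(j,t)$} is a history $P\in\cP$ together with a state $(Q,M,I)$ over $P$, in which $I$ consists of $j$ of the first $t$ spare copies of block $i$. Let $\Omega(j,t)$ be the number of such configurations.

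Fix a type, a tuple $Z=(z_1,\dots,z_h)$ of distinct vertices, and $0\le l\le h$. Let $w_l(Z)$ count the configurations in which all vertices of $Z$ are vacant and $z_1,\dots,z_l$ are pairwise nonadjacent in $E(P)$. For $l<h$ write $x=z_{l+1}$. For $y\notin Z$, let $Z^y$ be $Z$ with $x$ replaced by $y$.

The \emph{trace} of a history is the set of positions of its link copies rooted at $x$ or $y$. It has size at most $6\gamma N$. For such a set $A$ of positions and a body $B$, let $f_A(B)$ count the tuples $(P,Q,M,I)$ which are defined like configurations of the given type, except that $|M|=m-1$, and which satisfy the following conditions:
\begin{itemize}
\item $P$ has trace $A$, and $z_1,\dots,z_l$ are pairwise nonadjacent in $E(P)$;
\item the vertex $y$ and the vertices of $Z$ and $B$ are all distinct and vacant;
\item the copy $(y,B)$ has no edge in $E(P)$, and none of its vertices is adjacent in $E(P)$ to a vertex of $Z$.
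\end{itemize}
Since $x$ and $y$ are vacant, the function $f_A$ depends on the link copies rooted at $x$ or $y$ only through those at the positions in $A$. For a nonnegative vector $(u_a)_{a\le N}$, let $\tau(u_a)$ be the sum of its entries after the $\lfloor\beta N\rfloor$ largest are removed. As a minimum of linear functions, $\tau$ is superadditive.

\begin{lemma}\label{represent}
With high probability, for all $i,j,t,l,Z,y$ and $A$,
\[
\sum_{a\le N}f_A(B_{x,a})\ge\tau\big(f_A(B_{y,a})\big).
\]
\end{lemma}
\begin{proof}
Fix the parameters. Condition on $G_0$, the spare copies, and the sequences at all roots other than $x$ and $y$. Pass to the uniform model for these two roots, and condition on the positions in $A$. Now $f_A$ is determined. Apply Theorem~\ref{dkw} with deviation $\beta N/4$ to its values at the remaining positions, separately for $x$ and $y$. With probability at least $1-4e^{-\beta^2N/8}$, for every $\theta$,
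\[
|\{a:f_A(B_{x,a})>\theta\}|\ge|\{a:f_A(B_{y,a})>\theta\}|-\lfloor\beta N\rfloor .
\]
Take the positive part of the right side and integrate over $\theta\ge0$ to obtain the required inequality. There are at most $n^{h+5}e^{O(\gamma\log(1/\gamma))N}$ choices of parameters, and \eqref{compare} costs a factor $e^{O(\gamma)N}$. The union bound succeeds because $N\ge\gamma^4C\log n/2$.
\end{proof}

\begin{lemma}\label{swap}
Assume the conclusions of Lemmas~\ref{links} and~\ref{represent}. If $l<h$ and
\[
w_l(Z)\ge|\cP|\,\Lambda e^{-(C_1+1)q}>0,
\]
then $w_{l+1}(Z^y)\ge(\alpha/7)\,w_l(Z)$ for at least $\beta n$ vertices $y\notin Z$.
\end{lemma}
\begin{proof}
Let $\mathcal S$ be the set of configurations counted by $w_l(Z)$. Define $g_P(y,a)=0$ if the link copy at $(y,a)$ has a vertex adjacent in $E(P)$ to $Z$. Otherwise, let $g_P(y,a)$ be the number of members of $\mathcal S$ which have history $P$ and contain that link copy in $M$. For $y\notin Z$, the sum of $g_P(y,a)$ over all $P$ with trace $A$ equals $f_A(B_{y,a})$.

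Adding $(x,B_{x,a})$ to a tuple counted by $f_A(B_{x,a})$ gives a configuration counted by $w_{l+1}(Z^y)$. This map is injective as $A$ and $a$ vary. Hence
\begin{equation}\label{exchange}
w_{l+1}(Z^y)\ge\sum_A\sum_af_A(B_{x,a})\ge\sum_A\tau\big(f_A(B_{y,a})\big)\ge\sum_{P\in\cP}\tau\big(g_P(y,a)\big).
\end{equation}
For $y\in Z$ all $g_P(y,a)$ vanish, and we put $w_{l+1}(Z^y)=0$.

Let $V'$ consist of the $\lceil\beta n\rceil$ vertices $y$ with the largest values of $w_{l+1}(Z^y)$. Let $\mathcal H_P$ consist of all link copies rooted in $V'$ and, for each other root $y$, the $\lfloor\beta N\rfloor$ link copies with the largest values of $g_P(y,a)$. Then $|\mathcal H_P|\le3\beta nN$. Since $\beta$ is small in terms of $H$, Lemma~\ref{spread} and our hypothesis show that at least half of the members of $\mathcal S$ have $|M\cap\mathcal H_P|<m/2$. In any configuration, only $o(n)$ members of $M$ contain a neighbor of $Z$ in $E(P)$. Summing \eqref{exchange} over $y\notin V'$ therefore gives
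\[
\sum_{y\notin V'}w_{l+1}(Z^y)\ge\frac{|\mathcal S|}2\Big(\frac m2-o(n)\Big)\ge\frac{q|\mathcal S|}6 .
\]
So every $y\in V'$ has $w_{l+1}(Z^y)\ge q|\mathcal S|/6n\ge\alpha|\mathcal S|/7$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{completion}]
Fix $i$, write $\ell=\ell_i$, and put $\omega_u=(\alpha u/7n)^h$. Say that $j\le\ell$ is \emph{reached at time $t$} if
\[
\Omega(j,t)\ge|\cP|\,\Lambda e^{-C_1q}\,\omega_\ell\,\omega_{\ell-1}\cdots\omega_{\ell-j+1}.
\]
Once reached, a value remains reached. Since $\rho q\le\ell\le2\rho q$ and $\rho\log(1/\gamma)$ is small,
\begin{equation}\label{loss}
\omega_1\cdots\omega_\ell\ge\Big(\frac{\alpha\ell}{7en}\Big)^{h\ell}\ge e^{-q}.
\end{equation}

Condition on $G_0$ and the link copies, and reveal the spare copies in order. Suppose that after $t$ steps of block $i$ the largest value reached is $j<\ell$. Call a tuple $Z$ \emph{good} if $w_h(Z)\ge\omega_{\ell-j}\Omega(j,t)$. The good tuples are determined by what has been revealed. If the next spare copy has a good tuple as its sequence of vertices, then $\Omega(j+1,t+1)\ge w_h(Z)$, and $j+1$ is reached.

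Call the next step \emph{wasted} if there are at least $(\beta n)^h$ good tuples, but the step produces a spare copy whose tuple is not good. By Lemma~\ref{sampler}, a step is wasted with conditional probability at most $(1+O(\gamma))(1-\beta^h)\le1-\beta^h/2$. By Azuma's inequality, \whp\ every block has at least $\beta^hq/4>2\rho q$ steps which are not wasted. Assume this, the absence of blanks, and the conclusions of Lemmas~\ref{links} and~\ref{represent}.

We show by induction that there are histories of every length up to $k$, starting with the empty history. Suppose that $\cP\ne\emptyset$. By Lemma~\ref{start}, $0$ is reached at time $0$. Let $j<\ell$ be the largest value reached at time $t$, and put $u=\ell-j$. Every configuration of type $(j,t)$ has $uh$ vacant vertices, and so at least $u^h$ vacant tuples. Thus some $Z$ has $w_0(Z)\ge(u/n)^h\Omega(j,t)$. Apply Lemma~\ref{swap} for $l=0,\dots,h-1$ in turn; its hypothesis holds each time by \eqref{loss}. This produces at least $(\beta n)^h$ good tuples.

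Consequently every step which is not wasted increases the largest value reached, until $\ell$ is reached. Then $\Omega(\ell,q)>0$, and there is a history of length $i$.
\end{proof}

\section{Proof of Theorem \ref{almost}}

Take $\e$ small in terms of $\eta$ and $H$. The constant $C$ is chosen last. We begin by identifying the subgraphs which limit the packing.

The number $\mu_J$ equals $n^{v(J)-a\,e(J)}$, where $p=n^{-a}$. Between consecutive points among $0$, $1/d$ and the critical exponents, a single pair $(v_0,e_0)=(v(J),e(J))$ minimizes $v(J)-a\,e(J)$. For any other pair, the difference is an affine function of $a$ with integer slope, which is positive inside the interval and at $a=0$. Call the subgraphs of $H$ with parameters $(v_0,e_0)$ \emph{cores}. Since $p$ is $C$-generic,
\begin{equation}\label{gap}
\mu_J=n\Psi\text{ for cores},\qquad \mu_J\ge Cn\Psi\text{ for all other $J$ with an edge}.
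\end{equation}
Distinct cores are edge-disjoint, because $\mu_{J\cap J'}\mu_{J\cup J'}=\mu_J\mu_{J'}$ and $J\cap J'$ is not a core.

Call a family of $(1\pm O(\e))\kappa$ edge-disjoint tilings \emph{adequate} if they miss $O(\e n)$ vertices on average, and each vertex is missed by $O(\e\Psi^*)$ of them. It suffices to find an adequate family. We can then discard the $O(\sqrt\e\,\kappa)$ tilings which miss more than $\sqrt\e\,n$ vertices, and any surplus beyond $\kappa$.

We use two constructions. Cycles in hypergraphs are always Berge cycles; two edges sharing two vertices form a cycle of length $2$. The first construction needs a local way to choose matchings; compare \cite{KLSST}.

\begin{lemma}\label{local}
Let a hypergraph have edges of size at most $r$, maximum degree at most $\Delta$, where $\Delta\ge\e^{-r}$, and no cycle of length at most $2r\Delta+1$. Then it has a random matching which contains each edge with probability $(1-\e)/\Delta$. Moreover, the membership of an edge is determined by independent random variables attached to the edges within distance $r\Delta$ of it.
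\end{lemma}
\begin{proof}
Give the edges ranks in $[r\Delta]$ so that intersecting edges have different ranks, and process them by rank. Put $\pi=(1-\e)/\Delta$, and let $d_u(e)$ be the number of edges at $u$ of lower rank than $e$. If all vertices of $e$ are still free, select $e$ with probability $\pi/\prod_{u\in e}(1-\pi d_u(e))$, which is at most $1$. By induction, $u$ is free with probability $1-\pi d_u(e)$. This event depends only on edges reached from $u$ along paths of decreasing rank below that of $e$. For different $u\in e$ these sets of edges are disjoint, since there are no short cycles. So $e$ is selected with probability $\pi$.
\end{proof}

\begin{lemma}\label{first}
There is $C_2=C_2(H,\e)$ such that, if $\Psi\ge\log^{C_2}n$ or some vertex of $H$ lies in no core, then \whp\ $G_{n,p}$ contains an adequate family.
\end{lemma}
\begin{proof}
Let $k=\lfloor\kappa\rfloor$, and let $L$ be large in terms of $H$ and $\e$. A \emph{candidate} is an embedding $\varphi$ of $H$ in $K_n$ together with a color $c\in[k]$. Toss an independent coin for each candidate, with success probability $L/hD$; note that $D\ge\Psi\ge C$. A candidate is \emph{active} if its coin succeeds and its edges are present. Its \emph{sites} are the pairs $(\varphi(v),c)$ and the images of the cores. There are at most $r=h+e(H)$ of them.

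The expected number of active candidates at a site $(x,c)$ is $(1-o(1))L$. At a copy of a core $J$, given that this copy is present, it is at most
\[
\emb(J,H)\,\frac{nD}{\mu_J}\cdot k\cdot\frac L{hD}\le L,
\]
by the definition of $\kappa$.

Condition on a bounded set of candidates being active, and let $\Gamma$ be their union. For a further candidate, let $J\subseteq H$ be the preimage of its intersection with $\Gamma$. The expected number of active candidates with given $J$ and given color is $O_L(n/\mu_J)$. Say that the new candidate is \emph{attached} if it shares an edge or a site with the old ones. It is \emph{cleanly} attached if either $J$ is a single vertex, or $J$ is a core and the color is new. By \eqref{gap} and $k=O(\Psi)$:
\begin{equation}\label{attach}
\parbox{0.85\textwidth}{the expected number of attached active candidates is $O_L(1)$, and the expected number of those not cleanly attached is $O_L(1/C)$.}
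\end{equation}
A candidate sharing two sites with the old ones is never cleanly attached.

Consider the hypergraph whose edges are the site sets of the active candidates, and put $\Delta=\lfloor(1+\e)L\rfloor$. Call an active candidate \emph{spoiled} if another one is attached to it but not cleanly, or if it lies on a cycle of length at most $2r\Delta+1$, or if one of its sites has degree greater than $\Delta$.

We bound the indicator of being spoiled by a weighted count of witnesses. Give weight $1$ to each unclean attachment and to each short cycle. By \eqref{attach}, their expected number is $O_L(1/C)$. Let $j=\lfloor\e L/2\rfloor$, and give weight $((1+\e)L-j)^{-j}$ to each sequence of $j$ other active candidates at one of the sites. At a given site, the sequences in which every term is cleanly attached to what precedes it have expected number at most $L^j$. The others contribute $O_L(1/C)$. Thus, given that a candidate is active, its witnesses have expected weight at most
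\[
r(1+\e/2)^{-j}+O_L(1/C)\le\e .
\]

For a vertex $x$, let $X_x$ count the active candidates containing $x$, and let $X'_x$ be the total weight of their witnesses. Then $\mathbb EX_x=(1-o(1))Lk$ and $\mathbb EX'_x\le\e Lk$. Both variables, and their sums over $x$, are polynomials of degree $O_L(1)$ in the edge and coin indicators. Their partial derivatives of positive order have bounded expectation. To see this, build a witness by starting from a candidate containing one of the fixed variables and adding attached candidates one at a time; by the estimate behind \eqref{attach}, each step costs a factor $O_L(1)$.

Theorem~\ref{kimvu} now shows that \whp\ at least $(1-2\e)Lkn/h$ active candidates are unspoiled. If $\Psi\ge\log^{C_2}n$, it also shows that every vertex lies in at least $(1-2\e)Lk$ unspoiled ones.

Apply Lemma~\ref{local} to the unspoiled candidates. Two of them which share an edge also share a site, so the selected candidates form $k$ edge-disjoint tilings, one for each color. The selection indicators have a dependency graph of bounded degree, so we may split them into boundedly many independent classes and apply Chernoff's inequality. Hence \whp\ $(1-O(\e))kn/h$ candidates are selected. If $\Psi\ge\log^{C_2}n$, then \whp\ each vertex is covered in $(1-O(\e))k$ colors. If instead some vertex of $H$ lies in no core, then $\Psi^*\ge C\Psi$ by \eqref{gap}, and so $k\le\e\Psi^*$. In both cases the family is adequate.
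\end{proof}

In the remaining case we must control every vertex although $\kappa$ may be only a large multiple of $\log n$. We use three known results.

\begin{theorem}[Spencer \cite{Spe}]\label{spencer}
Let $J$ be strictly 1-balanced and $\delta>0$. If $\mu_J/n\ge C(J,\delta)\log n$, then \whp, for all $v\in V(J)$ and $x\in[n]$, there are $(1\pm\delta)\mu_J/n$ embeddings of $J$ in $G_{n,p}$ with $v\mapsto x$.
\end{theorem}

\begin{theorem}[Haxell \cite{Hax}]\label{haxell}
Suppose that each of finitely many demands has a family of sets of size at most $r$. Suppose also that, for every $j\ge1$, no set of at most $2rj$ elements meets all the sets in the families of $j$ demands. Then one can choose a set for each demand so that the chosen sets are pairwise disjoint.
\end{theorem}

\begin{theorem}[Pippenger, Spencer \cite{PS}; see also \cite{Kahn96}]\label{ps}
For fixed $h$, an $h$-uniform hypergraph with maximum degree at most $\Delta$, in which any two edges share at most one vertex, can be partitioned into $(1+o(1))\Delta$ matchings as $\Delta\to\infty$.
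\end{theorem}

\begin{lemma}\label{second}
If $\Psi<\log^{C_2}n$ and every vertex of $H$ lies in a core, then \whp\ $G_{n,p}$ contains an adequate family.
\end{lemma}
\begin{proof}
Here $\Psi=\Psi^*\ge C\log n$. Write $p=\lambda n^{-1/d}$, so that $\lambda\le\Psi$. The cores are then the tight subgraphs with the fewest edges, $\Psi=\lambda^{e_0}$, and $\lambda\to\infty$. In particular, cores are strictly 1-balanced, and so each is 2-connected or a single edge.

The cores of $H$ form no cycle, since the union of a cycle of $l$ cores would have $le_0$ edges on at most $l(v_0-1)$ vertices. So each component $H_1,\dots,H_t$ of their union is built by gluing on cores one at a time at single vertices, and is tight. Tight subgraphs are induced. Hence every other edge of $H$, which we call \emph{extra}, joins two different components.

Inside $G_{n,p}$ take independent graphs $G\sim G_{n,(1-\e)p}$ and $G^1,\dots,G^R\sim G_{n,p'}$, where $p'=\e p/R$ and $R=R(H,\e)$ is specified below.

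\medskip\noindent\textbf{Removing short cycles.}
Consider the hypergraph of copies of cores in $G$. We claim that \whp\ each vertex lies in only $O(1)$ copies which belong to cycles of length at most $2h$.

Define the \emph{excess} of a graph $\Gamma$ to be $e(\Gamma)-d(v(\Gamma)-1)$. By Markov's inequality, \whp\ $G$ has no subgraph of bounded order with excess at least $2d$. Adding a core copy which meets $\Gamma$ leaves the excess unchanged if the intersection is one vertex or the whole copy. Otherwise it raises the excess by at least a constant depending on $H$.

Start with $\Gamma=\{x\}$. Suppose that a core copy $F\ni x$, not contained in $\Gamma$, lies on a short cycle. Add the copies of this cycle in order, beginning with $F$. If the excess did not rise, then $F$ would be a block of the resulting graph. The other copies of the cycle would then use no edge of $F$, yet would join two of its vertices, which is impossible. So this operation can be repeated only boundedly often, proving the claim. Discard all core copies which lie on short cycles.

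\medskip\noindent\textbf{Building the components.}
For each remaining copy $F$, choose uniformly one of its embeddings in $H$. The inverse map is an embedding of a core of $H$ onto $F$. Put $a=(1-\e)^{e_0}\kappa/h$. Given a core $J$, a vertex $v$ of $J$ and $x\in[n]$, Theorem~\ref{spencer} shows that the expected number of these embeddings of $J$ with $v\mapsto x$ is
\[
(1\pm\e/100)(1-\e)^{e_0}\Psi/\emb(J,H),
\]
and $(1-\e)^{e_0}\Psi/\emb(J,H)\ge a$. By random thinning and Chernoff's inequality, we may arrange that this number is $(1\pm\e/10)(1-\e)^{h-j}a$ for all $v$ and $x$, whenever $J$ is the $j$th core in the gluing order of its component.

Now build copies of each $H_c$, starting from all embeddings of its first core. Suppose that the next core is glued on at $v$. At each vertex $z$, there are at least as many embeddings of the new core with $v\mapsto z$ as there are partial copies with $v\mapsto z$, and at most $1+O(\e)$ times as many. Choose a uniformly random set of the required number of embeddings, independently for each $z$, and match them arbitrarily to the partial copies. The embeddings sending another given vertex to $x$ have distinct values of $z$, as there are no 2-cycles. So Chernoff's inequality shows that a $1-O(\e)$ fraction of them is used, for every $x$. This maintains the counts needed for the next step.

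Call the resulting copies of $H_1,\dots,H_t$ \emph{pieces}. As there are no short cycles, they are genuine copies, and any two share at most one vertex. Each vertex lies in $(1\pm O(\e))\kappa$ pieces. Discarding an $O(\e)$ fraction at random, we may also assume that there are equally many pieces of each of the $t$ types.

\medskip\noindent\textbf{Joining the pieces.}
If $t=1$, the pieces are already copies of $H$. Otherwise we join them in $R$ rounds, using a fresh graph $G^i$ in each round. Let $\theta>0$ be small in terms of $H$, and let $R$ be least with $2(1-\theta)^R\le\e$.

At the start of a round, suppose that there are $\sigma\ge2^{-R}n\kappa/2h$ unused pieces of each type, and that each vertex lies in at most $u$ unused pieces. Initially $u=2\kappa$, and always $u\ge\e\kappa$. Let $Y$ be the set of vertices in more than $(1-\theta)u$ unused pieces. Give each $x\in Y$ exactly $\lceil\theta u\rceil$ demands.

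A tuple of unused pieces, one of each type, is \emph{admissible} if its pieces are vertex-disjoint and none of its \emph{cross pairs}, the pairs of vertices from different pieces, lies in a piece or in a copy of $H$ built earlier. A demand at $x$ may be met by an admissible tuple which contains $x$ and has all its extra edges in $G^i$. The set associated with this tuple consists of its pieces and its cross pairs. We check the condition of Theorem~\ref{haxell}.

Fix a nonempty $Y'\subseteq Y$. Some type has a set $\cC$ of at least $u|Y'|/2h^2$ unused pieces meeting $Y'$. Consider the tuples whose piece of that type lies in $\cC$. All but an $o(1)$ fraction are admissible, since $\kappa$ is at most polylogarithmic. Apply Lemma~\ref{robust} to the admissible ones, taking as elements their pieces and cross pairs, which are present with probability $1$, and the edges of $G^i$. We claim that $\Delta=O(\mu^2/|\cC|)$.

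To see this, fix one tuple and choose a second uniformly. They share a piece with probability $O(1/|\cC|)$, and a cross pair with probability $O(u^2/\sigma|\cC|)=o(1/|\cC|)$. Now suppose that their common extra edges form a nonempty graph $J\subseteq H$ without isolated vertices. Let $J$ meet $g$ of the components $H_c$, and let it meet $g_2$ of them in at least two vertices. Each vertex lies in at most $u$ unused pieces, and each pair in at most one. So this intersection contributes to $\Delta/\mu^2$ at most
\[
O\Big(\frac{u^{g-g_2}}{|\cC|\,\sigma^{g-1}}\Big)(p')^{-e(J)}
=O_\e\Big(\frac{\kappa^{1-g_2}\,n^{e(J)/d-(g-1)}}{|\cC|\,\lambda^{e(J)}}\Big).
\]
The union of $J$ and these $g$ tight components is a subgraph of $H$, which forces $e(J)\le d(g-1)$. If the inequality is strict, or if $g_2\ge1$, the contribution is $o(1/|\cC|)$. Otherwise $J$ is tight but is not a core. Then $e(J)>e_0$ and $\kappa\lambda^{-e(J)}=O(1/\lambda)$, so the contribution is again $o(1/|\cC|)$. This proves the claim.

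Lemma~\ref{robust} gives a constant $c=c(H)>0$ such that, with probability at least $1-e^{-cu|Y'|}$, no $cu|Y'|$ elements meet all the sets available to $Y'$. Since $u\ge\e\kappa=\Omega(\e C\log n)$, this holds \whp\ for all $Y'$ at once. For small $\theta$, Theorem~\ref{haxell} meets all the demands. Afterwards each vertex lies in at most $(1-\theta)u$ unused pieces. Since $(1-\theta)u|Y|\le h\sigma$, at most $\sigma/2$ pieces of each type have been used. So the next round can begin with $(1-\theta)u$ in place of $u$.

After $R$ rounds, each vertex lies in at most $\e\kappa$ unused pieces. It therefore lies in $(1\pm O(\e))\kappa$ of the copies of $H$ we have built, and any two of these copies share at most one vertex. Theorem~\ref{ps} partitions them into $(1\pm O(\e))\kappa$ tilings. Each vertex is missed by $O(\e\kappa)$ of these, so they form an adequate family.
\end{proof}

Lemmas~\ref{first} and~\ref{second} cover all cases, and Theorem~\ref{almost} follows.\qed

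\end{document}
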